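# Modular categories of cube-free dimension are solvable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify modular categories whose Frobenius–Perron dimension is a cube-free integer. Up to an Ising factor, each is obtained from a pointed modular category by gauging a group of coprime square-free order. We also prove that every braided fusion category of cube-free dimension is weakly group-theoretical, and that every fusion category of square-free dimension is solvable.

## 1. Introduction

We work over $\mathbb C$, and "dimension" means Frobenius–Perron dimension. A fusion category of integer dimension always carries its canonical positive spherical structure. We use the terms *solvable* and *(weakly) group-theoretical* as in [ENO1]. A *$G$-gauging* of a modular category is the $G$-equivariantization of a faithfully graded $G$-crossed braided extension of it [CGPW].

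**Previous results.** Let $m$ be square-free and let $p,q,r$ be distinct primes.

- For $m$ odd, modular categories of dimension $4m$ are products of pointed, Ising and metaplectic categories [BGNPRW].
- Bruillard, Plavnik and Rowell [BPR] classified dimension $p^3m$, and Dong and Natale [DN] treated dimension $p^am$. See [BD] for recent work on the degenerate case.
- Natale [Na1] proved that modular categories of dimension $p^aq^bm$ are weakly group-theoretical. She proved the same for integer dimensions below $1800$ and odd dimensions below $33075$.
- Etingof, Nikshych and Ostrik [ENO1] proved that fusion categories of dimension $p^aq^b$ are solvable, and that integral ones of dimension $pqr$ are group-theoretical.

Apart from finitely many dimensions, these results on modular categories allow at most two repeated primes. The results on general fusion categories allow at most three primes. The following theorems allow any number, and to my knowledge they are new.

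**Theorem A.** *Every braided fusion category whose dimension is a cube-free integer is weakly group-theoretical.*

**Theorem B.** *Let $\mathcal C$ be a modular category whose dimension is a cube-free integer. Then $\mathcal C$ is solvable. It is braided equivalent to $\mathcal G$ or to $\mathcal I\boxtimes\mathcal G$, where $\mathcal I$ is an Ising category and $\mathcal G$ is a $G$-gauging of a pointed modular category $\mathcal C(A,Q)$, with $|G|$ square-free and prime to $|A|$.*

*Conversely, for such $(A,Q)$ and $G$, every homomorphism $G\to O(A,Q)$ can be gauged. The corresponding $G$-crossed extensions form a torsor over $H^3(G,\mathbb C^\times)$.*

**Theorem C.** *Every fusion category of square-free integer dimension is solvable. If it is integral, it is group-theoretical.*

Since $\dim\mathcal G=|A||G|^2$, the dimension $4m$ theorem of [BGNPRW] falls under the case $|G|\le2$ of Theorem B. Theorem B also proves the cube-free case of the conjecture that odd-dimensional modular categories are solvable [CP, Conjecture 1.2]. By Theorem C and [ENO1, Theorem 1.5], semisimple Hopf algebras of square-free dimension are group-theoretical and satisfy Kaplansky's sixth conjecture.

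Theorem A cannot assert solvability, as $\operatorname{Rep}(A_5)$ shows. Solvability in Theorem B fails if a single fourth power is allowed, since $\mathcal Z(\operatorname{Vec}_{A_5})$ has dimension $2^43^25^2$. We do not treat cubes, so our theorems do not contain Natale's.

The main step is the following.

**Theorem D.** *An integral modular category of cube-free dimension whose only fusion subcategories are $\operatorname{Vec}$ and itself is pointed.*

The proof is modelled on Brauer's theory of blocks and sections. We factor the normalized $S$-matrix as $s=\prod_p s_p$ and show that $s_p$ is block diagonal with denominator $p$. For each $p$ we then construct a set $R_p$ of simple objects, which imitates the objects of $\mathcal Z(\operatorname{Vec}_G)$ supported on $p$-regular elements. The objects of $\bigcap_pR_p$ turn out to centralize one another.

Studying Galois symmetry one prime at a time follows [BGNPRW]. Our use of trace congruences for indicators is inspired by the proof of Cauchy's theorem in [KSZ].

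## 2. Setting and tools

General facts about fusion categories can be found in [EGNO, DGNO].

### 2.1 Characters

Let $\mathcal C$ be a modular category of integer dimension. Let $I$ be its set of simple objects, with dimensions $d_X$ and twists $\theta_X$. Put $V=K_0(\mathcal C)\otimes\mathbb C$, with orthonormal basis $I$. Functions on $I$ act on $V$ as diagonal matrices. For $J\subseteq I$ and $y\in V$, write $y|_J=1_Jy$ and $V_J=1_JV$.

The characters of the algebra $V$ are given by $\chi_Y(X)=S_{XY}/d_Y$. These numbers are cyclotomic integers and $|\chi_Y(X)|\le d_X$. One has $\chi_Y(X)=d_X$ exactly when $X$ and $Y$ centralize each other [Mü]. The primitive idempotents are
$$e_Y=c_Y^{-2}\sum_X\overline{\chi_Y(X)}\,X,\qquad c_Y^2=\frac{\dim\mathcal C}{d_Y^2}=\sum_X|\chi_Y(X)|^2\in\mathbb Z .$$
Galois automorphisms permute the $\chi_Y$, and the resulting permutations of $I$ preserve dimensions.

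We use the AM–GM inequality in this form:

**(AG)** A finite Galois-stable multiset of positive algebraic integers has mean at least $1$, with equality only if every member equals $1$.

### 2.2 A counterexample

Until the end of Section 7, $\mathcal C$ is a counterexample to Theorem D. Its pointed subcategory is trivial, and so is the centralizer of any nontrivial simple object. Thus:

**(H)** If $X,Y\in I\setminus\{\mathbf 1\}$, then $d_X>1$ and $\chi_Y(X)\ne d_X$.

**Lemma 2.1.** *We have $\dim\mathcal C=n^2$ with $n>1$ square-free. For each prime $p$ there is $Y\in I$ such that $p$ does not divide $c_Y=n/d_Y$.*

*Proof.* This is Burnside's vanishing argument; compare [Bu]. Let $Y\neq\mathbf 1$. The numbers $|\chi_X(Y)|^2$, taken with multiplicities $d_X^2$, form a Galois-stable multiset of mean $1$. One of them is $d_Y^2>1$, so by (AG) some $S_{XY}$ vanishes.

Hence every $\chi_Y$ with $Y\ne\mathbf 1$ kills $\prod_XX$. This product is therefore $(\prod_X d_X)e_{\mathbf 1}$, and so $\dim\mathcal C$ divides $\prod_Xd_X$. Since $d_X^2$ divides the cube-free number $\dim\mathcal C$, both assertions follow. ∎

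### 2.3 The congruence representation

Put $\mathfrak s=\begin{pmatrix}0&-1\\1&0\end{pmatrix}$ and $\mathfrak t=\begin{pmatrix}1&1\\0&1\end{pmatrix}$. Let $\rho$ be a linear lift of the projective representation of $\mathrm{SL}_2(\mathbb Z)$ on $V$. It is unitary, $s=\rho(\mathfrak s)=\varepsilon S/n$ with $\varepsilon^4=1$, and $t=\rho(\mathfrak t)$ is proportional to $\operatorname{diag}(\theta_X)$. There is a lift with $\varepsilon=1$.

Put $r=s\mathbf 1$, so that $r_Y=\varepsilon/c_Y$. Then
$$(sx)_Y=\chi_Y(x)\,r_Y\qquad(x\in V).\tag{1}$$

We use the following results of [NS2] and [DLN, Theorem II]. The representation $\rho$ factors through $\mathrm{SL}_2(\mathbb Z/\operatorname{ord}t)$. Fix a common multiple $M$ of $n$ and the orders of $t$ for all lifts. Then $\rho$ has entries in $\mathbb Q(\zeta_M)$. For $\gamma\in\Delta=(\mathbb Z/M)^\times$, the automorphism $\sigma_\gamma:\zeta_M\mapsto\zeta_M^\gamma$ satisfies
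$$\sigma_\gamma(\rho(g))=\rho\big(\operatorname{diag}(\gamma,1)\,g\,\operatorname{diag}(\gamma,1)^{-1}\big).$$
Let $\gamma$ act on $V$ by $\rho(\operatorname{diag}(\gamma,\gamma^{-1}))$. This is a signed permutation matrix. The underlying permutation satisfies $\chi_{\gamma Y}=\sigma_\gamma^{-1}\chi_Y$ on $K_0(\mathcal C)$, so it fixes $\mathbf 1$ and preserves dimensions. If $\varepsilon=1$, there are no signs, because $\gamma r=\sigma_\gamma(r)=r$.

For a set of primes $\pi$, let $M_\pi$ be the $\pi$-part of $M$. Regard $\Gamma_\pi=\mathrm{SL}_2(\mathbb Z/M_\pi)$ and $\Delta_\pi=(\mathbb Z/M_\pi)^\times$ as direct factors of $\mathrm{SL}_2(\mathbb Z/M)$ and $\Delta$. Let $s_\pi,t_\pi$ be the images under $\rho$ of $\mathfrak s,\mathfrak t\in\Gamma_\pi$. Write $p'$ for the set of primes other than $p$, so that $s=s_ps_{p'}$.

The Galois formula shows that $s_\pi$ has entries in $\mathbb Q(\zeta_{M_\pi})$ and that
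$$\sigma_\gamma(s_\pi)=\gamma s_\pi=s_\pi\gamma^{-1}\qquad(\gamma\in\Delta_\pi).\tag{2}$$
The matrix $s_\pi^2$ is the action of $-1\in\Delta_\pi$. Hence $\overline{s_\pi}=s_\pi^{-1}$, and unitarity shows that $s_\pi$ is symmetric.

### 2.4 Indicators

Let $N_x$ be multiplication by $x\in V$. For coprime integers $m,l$, choose $g\in\mathrm{SL}_2(\mathbb Z)$ with first row $(m,l)$, and put
$$W_{m,l}(x)=\rho(g)^{-1}N_x\,\rho(g).$$
By (1), $N_x$ commutes with $s^{-1}ts$. Hence $W_{m,l}(x)$ depends only on $(m,l)$ modulo $M$.

We need the following consequence of [NS2, §2 and Theorem 5.4].

**(Ind)** For $U,X,Y\in I$ and $m\ge1$ there is an operator $E$ of finite order on $\operatorname{Hom}(X\otimes Y^*,U^{\otimes m})$ such that, for all $l\in\mathbb Z$ and $k=\gcd(m,l)$,
$$\operatorname{Tr}E^l=W_{m/k,\,l/k}(U^k)_{XY}.$$

Here $\operatorname{Tr}E^l$ is the generalized indicator $\nu^{X\boxtimes Y^*}_{m,l}(U)$, where $\mathcal Z(\mathcal C)=\mathcal C\boxtimes\mathcal C^{\mathrm{rev}}$. Let $\nu(m,l)$ be the matrix of these indicators. The center carries the representation $\rho\otimes\bar\rho$, so the equivariance theorem reads $\nu((m,l)g)=\rho(g)^{-1}\nu(m,l)\rho(g)$. Together with $\nu(k,0)=N_U^k$, this gives (Ind).

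## 3. Blocks

For each prime $p\mid M$, fix a prime $\mathfrak p$ over $p$ in the ring of all algebraic integers. Two objects $X,Y\in I$ lie in the same *$p$-block* if $\chi_X\equiv\chi_Y\pmod{\mathfrak p}$ on $K_0(\mathcal C)$. Blocks are $\Delta_p$-stable, since $\Delta_p$ is the inertia group at $p$.

Say that $Y$ has *$p$-defect zero* if $p\nmid c_Y$. In that case $e_Y$ is $\mathfrak p$-integral, so $\{Y\}$ is a block. All other objects and blocks are called *$p$-full*. A $p$-full object has dimension prime to $p$.

**Proposition 3.1.**

1. *The matrices in $\rho(\Gamma_{p'})$ are integral at all primes over $p$. The matrix $ps_p$ has entries in $\mathbb Z[\zeta_{M_p}]$.*
2. *For each $p$-block $B$, the space $V_B$ is $\Gamma_p$-stable.*
3. *If $B$ is $p$-full, there is a $\mathfrak p$-unit $\eta$ such that $p(s_p)_{XY}\equiv\eta\, d_Xd_Y\pmod{\mathfrak p}$ for $X,Y\in B$.*

*Proof.* By (Ind), $W_{m,l}(U)$ has algebraic integer entries when $m>0$. Suppose also that $p\mid m$. For $x$ with $\mathfrak p$-integral coefficients, we have
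$$\big(W_{m,l}(x)_{XY}\big)^p\equiv W_{m/p,\,l}(x^p)_{XY}\pmod{\mathfrak p}.\tag{3}$$
For $x\in I$, this is the congruence $(\operatorname{Tr}E^l)^p\equiv\operatorname{Tr}E^{lp}$. The general case follows because $V$ is commutative, so both sides are Frobenius-semilinear in $x$ modulo $\mathfrak p$.

Choose $m=p^j$ and $l$ with
$$(m,l)\equiv(0,-1)\pmod{M_p},\qquad (m,l)\equiv(1,0)\pmod{M_{p'}}.$$
Then $W_{m,l}(x)=s_p^{-1}N_xs_p$ and $W_{1,l}(x)=t_pN_xt_p^{-1}$.

(1) Fix $Y$, and let $Y'$ be its image under $-1\in\Delta_p$. The element $x=c_Y^2e_{Y'}$ has integral coefficients and satisfies $x^2=c_Y^2x$. Since $N_{e_{Y'}}=s^{-1}1_{\{Y'\}}s$, we get
$$W_{m,l}(x)=c_Y^2\,s_{p'}^{-1}1_{\{Y\}}s_{p'}.$$
Let $z=(s_{p'})_{YX}$. Since $s_{p'}$ is symmetric and $s_{p'}^2$ is a signed permutation, one entry of this matrix is $\pm c_Y^2z^2$. Thus $c_Y^2z^2$ is an algebraic integer. By (3), it lies in $\mathfrak p$ if $p\mid c_Y$.

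Normalize the $\mathfrak p$-adic valuation so that $p$ has valuation $1$. As $c_Y$ is square-free, $z$ has valuation greater than $-1$. But $z$ lies in $\mathbb Q(\zeta_{M_{p'}})$, which is unramified at $p$. So $z$ is $\mathfrak p$-integral. The choice of $\mathfrak p$ was arbitrary, and $s_{p'},t_{p'}$ generate the finite group $\rho(\Gamma_{p'})$. This proves the first assertion.

Applied to the other primes dividing $M$, it shows that $s_p$ is integral at those primes. At primes not dividing $M$, all of $\rho$ is integral. Finally $ps_p=(ps)s_{p'}^{-1}$ is integral at $p$ by (1).

(2) The idempotent $e=\sum_{Y\in B}e_Y$ has coefficients in $\mathbb Q(\zeta_M)$. They are $\mathfrak p$-integral, by lifting of idempotents over the completion. Apply (3) $j$ times. The $p^j$-th power map is trivial on the residue field of $\mathbb Q(\zeta_M)$, and $t_p\equiv1$. We obtain
$$s_p^{-1}N_es_p\equiv N_e\pmod{\mathfrak p}.$$
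Now $N_e=s^{-1}1_Bs$, and $1_B$ commutes with $\Delta_p$, in particular with $s_p^2$. Conjugation by $s_{p'}$ therefore gives
$$e':=s_p^{-1}1_Bs_p\equiv1_B\pmod{\mathfrak p}.$$
By (2) of §2.3, $e'$ is rational, so this congruence holds modulo $p$. Hence $1_Bs_p-s_p1_B=s_p(e'-1_B)$ is $\mathfrak p$-integral.

It follows that $(s_p)_{XY}$ is an algebraic integer for $X\in B$ and $Y\notin B$. All its conjugates have modulus at most $1$. If it is nonzero, it has modulus $1$ and is the only nonzero entry in column $Y$. Then $e'_{YY}=1$, contradicting $e'\equiv1_B$. So $s_p$ preserves $V_B$, as does $t_p$.

(3) Row $Y$ of $ps_p$ is $(\varepsilon pd_Y/n)\,(\chi_Y(U))_{U\in I}\,s_{p'}^{-1}$. For $Y\in B$, its reduction is $d_Y$ times a fixed nonzero vector, which is supported on $B$. Symmetry of $s_p$ gives the claim. ∎

**Normalization.** Start with a lift having $\varepsilon=1$. If $Y$ has $p$-defect zero, then $\Gamma_p$ acts on $\mathbb CY$ by a character $\lambda_p$, which is trivial on $\Delta_p$. Such a $Y$ exists by Lemma 2.1.

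The vector $r$ has no zero coordinate, and it is an eigenvector of $s_pt_ps_p^{-1}$ with eigenvalue $(t_p)_{\mathbf 1\mathbf 1}$. So $\lambda_p(\mathfrak t)=(t_p)_{\mathbf 1\mathbf 1}$. Since the conjugates of $\mathfrak t$ generate $\Gamma_p$, the character $\lambda_p$ is independent of $Y$. Replace $\rho$ by $\rho\otimes\prod_p\lambda_p^{-1}$. From now on:

- $t=\operatorname{diag}(\theta_X)$ and $\varepsilon=\pm1$;
- $\Delta$ acts by permutations of $I$, and $-1$ acts by duality;
- $\Gamma_p$ fixes every object of $p$-defect zero.

In particular $\Gamma_p$ acts trivially if $p\nmid n$. **All primes considered in Sections 4–7 divide $n$.**

The diagonal entry of $t_p$ at $Y$ is the $p$-part $\theta_Y^{(p)}$ of $\theta_Y$. For $q\neq p$, the function $\theta^{(p)}$ is constant on $q$-blocks. Indeed, $t_p$ commutes with $s_q$, whose entries within a block are nonzero.

## 4. Sections

Fix $p$, and let $P_\zeta$ be the projection onto the $\zeta$-eigenspace of $t_p$. Call a vector *Borel-fixed* if it is fixed by $t_p$ and $\Delta_p$. Let $B_0$ be the $p$-block of $\mathbf 1$. Its twists have $p$-power order. Put
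$$B_0^1=\{X\in B_0:\theta_X=1\},\qquad B_0^\times=B_0\setminus B_0^1 .$$
The vectors
$$v=s_p\mathbf 1=s_p^{-1}\mathbf 1=\frac1p\sum_{X\in B_0}a_XX,\qquad u=s_{p'}\mathbf 1=sv$$
are rational and $\Delta$-fixed by (2). The $a_X$ are integers prime to $p$ by Proposition 3.1, and $\sum a_X^2=p^2$. Also $r=s_{p'}v=s_pu$, and $u$ is Borel-fixed.

Define a function $f=f_p$ on $I$ by
$$fr=r-u=(s_p-1)u .$$
It is rational-valued and $\Delta$-invariant. It equals $1-\chi_Y(v)$ at $Y$, so it is integral away from $p$. Since $u$ is $p$-integral and $t_p$-fixed, $f$ is integer-valued, and
$$f(Y)=0\ \text{ if $Y$ has $p$-defect zero},\qquad f(Y)\equiv1\ (\mathrm{mod}\ p)\ \text{ if $Y$ is $p$-full},\qquad f(Y)=1\ \text{ if }\theta^{(p)}_Y\ne1.\tag{4}$$

For $j$ prime to $p$, the matrices $\mathfrak s\mathfrak t^j\mathfrak s$ and $\mathfrak t^{-1/j}\mathfrak s$ in $\Gamma_p$ have proportional first columns. Hence
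$$s_pt_p^js_p\,y=t_p^{-1/j}s_p\,y\qquad\text{for Borel-fixed }y.\tag{5}$$
Taking $y=\mathbf 1$ and $j=1$, and pairing with $\mathbf 1$, gives
$$\sum_{X\in B_0}a_X^2\theta_X=p\,a_{\mathbf 1}.\tag{6}$$

**Lemma 4.1.** *Let $J\subseteq B_0$ and $x=\sum_{X\in J}\operatorname{sgn}(a_X)X$. Suppose that $s_{p'}x$ is supported on $p$-full objects. Then $|a_X|=1$ for $X\in J$, the vector $x$ is $\Delta_{p'}$-fixed, and*
$$s_{p'}x=p\,r|_{\Sigma_J}$$
*for a set $\Sigma_J\subseteq I$ that is a union of $q$-blocks for every $q\neq p$.*

*Proof.* Write $s_{p'}x=p\,\phi\, r$ for a function $\phi$. Then $\phi(Y)=\chi_Y(s_p^{-1}x)/p$ is integral away from $p$. It is integral at $p$ by the hypothesis and Proposition 3.1(1). Unitarity gives
$$\sum_Yr_Y^2|\phi(Y)|^2=\frac{|J|}{p^2},\qquad \sum_Yr_Y^2\phi(Y)=\frac{\langle x,v\rangle}{p}=\frac1{p^2}\sum_{X\in J}|a_X|\ \ge\ \frac{|J|}{p^2}.$$
The same identities hold for every Galois conjugate of $\phi$.

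For a nonzero cyclotomic integer $z$, consider
$$|z|^2-\operatorname{Re}z=\tfrac12|z-1|^2+\tfrac12(|z|^2-1).$$
By (AG), its Galois average is nonnegative and vanishes only if $z=1$. Comparing the two sums shows that $\phi$ takes only the values $0$ and $1$, and that $|a_X|=1$ on $J$.

The formula for $\phi$ shows that it is constant on each $q$-block modulo a prime over $q$. It is therefore constant on each $q$-block. Finally, $s_{p'}x$ is rational, so $x$ is $\Delta_{p'}$-fixed by (2). ∎

The lemma applies to $J=\{Z\}$ for each $Z\in B_0^\times$, because $s_{p'}Z$ is a $t_p$-eigenvector with eigenvalue $\theta_Z\ne1$. Thus $a_Z=\pm1$, and $Z$ is $\Delta_{p'}$-fixed. From $P_\zeta r=s_{p'}P_\zeta v$ we get
$$\{Y\in I:\theta_Y^{(p)}=\zeta\}=\bigsqcup_{Z\in B_0,\ \theta_Z=\zeta}\Sigma_Z\qquad(\zeta\ne1).\tag{7}$$
In particular, every eigenvalue of $t_p$ already occurs on $B_0$.

## 5. Primes of level $p$

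In this section assume that $t_p^p=1$. Then $\Gamma_p$ acts through $\mathrm{SL}_2(\mathbb F_p)$.

The irreducible representations with a nonzero Borel-fixed vector are the constituents of $\mathbb C[\mathbb P^1(\mathbb F_p)]$. They are the trivial representation and the Steinberg representation $\mathrm{St}$. On $\mathrm{St}$ we have $\mathfrak s^2=1$, and each $p$-th root of unity is a simple eigenvalue of $\mathfrak t$. A Borel-fixed unit vector $\beta\in\mathrm{St}$ is proportional to $[\infty]-\frac1{p+1}\sum_{\ell\in\mathbb P^1}[\ell]$. Hence
$$\langle\mathfrak s\beta,\beta\rangle=-\frac1p,\qquad\|P_\zeta\mathfrak s\beta\|^2=\frac{p+1}{p^2}\quad(\zeta^p=1,\ \zeta\ne1).\tag{8}$$

**Lemma 5.1.** *If $B$ is a $p$-full block, then $\mathrm{St}$ occurs exactly once in $V_B$. If $\beta$ is a Borel-fixed unit vector in this copy, then $fr|_B=\lambda(s_p-1)\beta$ for some $\lambda\ne0$.*

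*Proof.* The Borel-fixed subspace of $V_B$ has a basis consisting of the sums over the $\Delta_p$-orbits $O\subseteq B$ on which $\theta^{(p)}=1$. On this subspace consider $H=pP_1s_p$. It acts as $p$ on the trivial isotypic part and as $-1$ on the Steinberg part. Its matrix entries are
$$H_{O'O}=\sum_{Y\in O}p(s_p)_{XY}\qquad(X\in O').$$
By Proposition 3.1 this matrix is integral, and it has rank at most one modulo $\mathfrak p$. So the eigenvalue $-1$ has multiplicity at most one.

On the other hand, $u|_B$ is Borel-fixed, and $(s_p-1)(u|_B)=fr|_B\ne0$ by (4). So $u|_B$ is a $\Gamma_p$-invariant vector plus $\lambda\beta$, with $\lambda\ne0$. ∎

Now take $B=B_0$. By (8),
$$fr|_{B_0^1}=-\lambda(1+1/p)\,\beta.\tag{9}$$
We may therefore take $\beta$ real. For a $\Delta_p$-orbit $O\subseteq B_0^1$, define its *weight* to be $w(O)=(p+1)\|\beta|_O\|^2$.

The weight is positive and rational by (4) and (9). On the Borel-fixed subspace we have $H=p-(p+1)\beta\beta^{T}$, so $w(O)=p-H_{OO}$ is an algebraic integer. Thus **weights are positive integers**.

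We have $\langle r,\beta\rangle=\langle s_pu,\beta\rangle=-\lambda/p$. Computing the same inner product from (9) gives the second of the identities
$$\sum_Ow(O)=p+1,\qquad\sum_O\frac{w(O)}{f(O)}=1.\tag{10}$$

Fix a primitive $p$-th root of unity $\zeta$, and let $Z_1,\dots,Z_k$ be the objects of $B_0$ with twist $\zeta$. Computing $\|P_\zeta s_p\mathbf 1\|^2$ by (8) gives
$$k=w(\{\mathbf 1\})\ge1 .$$
Both $P_\zeta v$ and $P_\zeta(r|_{B_0})$ are multiples of $P_\zeta s_p\beta$. Hence the $Z_i$ have a common coefficient $a_{Z_i}=a=\pm1$ and a common dimension $h$. By (H), $h>1$.

Put $z=pP_\zeta v=a\sum_i Z_i$. Then $sz=p\,s_pP_\zeta s_pu$. By (8), its restriction to $B_0^1$ is $\lambda(1+1/p)\beta$. Comparing with (1) and (9), we find
$$f(Y)=-a\sum_{i=1}^k\chi_Y(Z_i)\qquad(Y\in B_0^1).\tag{11}$$

**Proposition 5.2.** *Exactly one $\Delta_p$-orbit $O_p\subseteq B_0^1$ satisfies $f(O_p)=1$. It has weight $1$ and differs from $\{\mathbf 1\}$. Moreover, $h\mid d_X$ for $X\in O_p$.*

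*Proof.* By (11), $|f(\mathbf 1)|=kh>1$. By (11) and (H), $f(Y)\ne f(\mathbf 1)$ for all $Y\in B_0^1\setminus\{\mathbf 1\}$.

Let $\kappa$ be the total weight of the orbits on which $f=1$. On every other orbit, (4) gives
$$-\frac1{p-1}\le\frac1f\le\frac1{p+1}.$$
If $\kappa=0$, then (10) forces $f=p+1$ on all orbits. If $\kappa\ge2$, then (10) gives
$$1-\kappa\ge-\frac{p+1-\kappa}{p-1}.$$
This forces $\kappa=2$, and $f=1-p$ on all orbits where $f\ne1$.

In either case $f$ takes a single value other than $1$, and that value has modulus $p+1-\kappa$. So $\{\mathbf 1\}$ is the only orbit with $f\neq1$. Then
$$k=w(\{\mathbf 1\})=p+1-\kappa=|f(\mathbf 1)|=kh,$$
which contradicts $h>1$. Thus $\kappa=1$.

For $X\in O_p$, multiplying (11) by $d_X$ gives $d_X=-ah\sum_i\chi_{Z_i}(X)$. So $h\mid d_X$. ∎

## 6. Reduction to odd dimension and square-free level

**Lemma 6.1.** *The integer $n$ is odd.*

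*Proof.* Otherwise take $p=2$. The $a_X$ are odd and $\sum a_X^2=4$, so $|B_0|=4$ and $a_X=\pm1$. By (6), $|B_0^1|\ne4$. Recall that $r|_{B_0}=s_2(u|_{B_0^1})$. In each remaining case we find $Y\ne\mathbf 1$ with $d_Y=1$, contrary to (H).

If $B_0^1=\{\mathbf 1\}$, then $r|_{B_0}$ is proportional to $v$. All four objects have dimension $1$.

Suppose that $B_0^1=\{\mathbf 1,X\}$ has two elements. Then $X$ is $\Delta_2$-fixed, so $2s_2X=\sum_{Y\in B_0} b_YY$ has odd integer coefficients. By unitarity, $b_Y=\pm1$ and $\sum a_Yb_Y=0$. Choose $Y\ne\mathbf 1$ with $a_Yb_Y=a_{\mathbf 1}b_{\mathbf 1}$. Since $2a_Yr_Y=u_{\mathbf 1}+a_Yb_Yu_X$, we get $|r_Y|=|r_{\mathbf 1}|$.

Suppose that $|B_0^1|=3$. By (6), the fourth object has twist $-1$. Hence $t_2^2=1$ by (7), and Section 5 applies with $k=1$. The orbits $\{\mathbf 1\}$ and $O_2$ have weight $1$, and the total weight is $3$. So there is a third orbit $\{Y\}$, also of weight $1$. By (10), $f(Y)=-f(\mathbf 1)$. By (9), the weight of a singleton is proportional to $f^2d^2$. Thus $d_Y=1$. ∎

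An integral fusion category of odd dimension has no self-dual simple object other than $\mathbf 1$ [NS1, Corollary 8.2]. Each $Z\in B_0^\times$ is $\Delta_{p'}$-fixed, so $-1\in\Delta_p$ sends it to $Z^*\neq Z$. The stabilizer of $Z$ in the cyclic group $\Delta_p$ therefore has odd order.

Let $\theta_Z$ have order $p^e$. Since $\theta_{\gamma Z}=\theta_Z^{\gamma^{-2}}$, every element of this stabilizer is $\pm1$ modulo $p^e$, and hence is $1$ modulo $p^e$. Therefore
$$p^{e-1}(p-1)\ \text{ divides }\ |\Delta_pZ|.\tag{12}$$

**Lemma 6.2.** *For every $p$ we have $t_p^p=1$.*

*Proof.* Otherwise, by (7), some $Z\in B_0^\times$ has $e\ge2$. Since $|B_0|\le p^2$ and $p\geq3$, (12) shows that $e=2$ and that the orbit $\Omega=\Delta_pZ$ has exactly $p(p-1)$ elements. Its twists sum to zero. Put $L=B_0\setminus\Omega$, so that $\sum_{X\in L}a_X^2=p$.

Suppose that $L$ contains an object with nontrivial twist. By (12), $L$ then consists of $\mathbf 1$ and one orbit of $p-1$ objects with twists of order $p$. Equation (6) equates a quadratic Gauss sum, of modulus $\sqrt p$, with $\pm p$. This is impossible. Hence $L=B_0^1$, and (6) gives $a_{\mathbf 1}=1$.

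On $V_{B_0}$, the average of $t_p^j$ over $j\in(\mathbb Z/p^2)^\times$ is $P_1$. Averaging (5) shows that $P_1s_py$ is fixed by $s_p$ for every Borel-fixed $y\in V_{B_0}$. In particular $s_p$ fixes $v|_L$ and $r|_L$, and
$$s_p(\mathbf 1-v|_L)=v|_\Omega .$$

Let $O\subseteq L\setminus\{\mathbf 1\}$ be a $\Delta_p$-orbit, with sum $y$ and common coefficient $a_O$. By (2), the vector $ps_py$ has integer coordinates and takes a constant value $b$ on $\Omega$. Hence
$$\pm b(p-1)=\langle ps_py,\,v|_\Omega\rangle=p\langle y,\,\mathbf 1-v|_L\rangle=-|O|a_O .$$
So $|O||a_O|\ge p-1$. As $\sum_O|O|a_O^2=p-1$, there is exactly one such orbit, with $|O|=p-1$ and $a_O=\pm1$.

Finally, $\langle r|_L,\mathbf 1-v|_L\rangle=\langle r|_L,v|_\Omega\rangle=0$. For $Y\in O$ this reads
$$1-\frac1p-\frac{(p-1)a_Od_Y}{p}=0 .$$
So $d_Y=1$, contrary to (H). ∎

Section 5 now applies to every prime. Moreover $k\ge2$, because $Z_1$ and $Z_1^*$ are distinct objects of $B_0$ with the same twist.

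## 7. Combining the primes

For each prime $q$, let $\Pi_q$ be the projection onto the Steinberg isotypic part of $V$ for $\Gamma_q$. Let $E_q$ be the orthogonal projection onto
$$\bigoplus_{b}\mathbb C\,f_qr|_b,$$
where $b$ runs over the $q$-full blocks.

By Lemma 5.1, $E_q$ is the image of an element of the group algebra of $\mathrm{SL}_2(\mathbb F_q)$. That element acts on $\mathrm{St}$ as the projection onto $\mathbb C(\mathfrak s-1)\beta$, and as zero on the other irreducibles. Thus $E_q$ commutes with $\Gamma_{q'}$. Put $E_\pi=\prod_{q\in\pi}E_q$ and $\Pi_\pi=\prod_{q\in\pi}\Pi_q$.

A *$\pi$-class* is a class of the equivalence relation on $I$ generated by the $q$-blocks for $q\in\pi$. For a $\pi$-class $K$, the space $V_K$ is $\Gamma_\pi$-stable. Call $K$ *Steinberg* if $E_\pi V_K\ne0$.

By (4), a vector in the image of $E_q$ is either zero or nowhere zero on each $q$-block, and it vanishes on objects of $q$-defect zero. So a nonzero vector of $E_\pi V_K$ is nowhere zero on $K$. Consequently, if $K$ is Steinberg, then:

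- every object of $K$ is $q$-full for all $q\in\pi$;
- for $\pi_0\subseteq\pi$, every $\pi_0$-class contained in $K$ is Steinberg.

Fix $p$ again, with the notation of Sections 4 and 5. Define the *type* of a $p$-full object $Y$ to be the tuple
$$\tau(Y)=(\tau_Z(Y))_{Z\in B_0^\times},\qquad\tau_Z(Y)=\chi_Y(Z)/f_p(Y).$$

**Lemma 7.1.** *Let $q\neq p$. The type is constant on every $q$-block contained in a Steinberg $\{p,q\}$-class.*

*Proof.* Let $K$ be the class, and choose $0\ne\omega\in E_pE_qV_K$. For $Z\in B_0^\times$, put $A_Z=p\,a_Z\,s_p1_{\Sigma_Z}$. This operator preserves $V_B$ for each $p$-block $B$. By Lemma 4.1, it commutes with $\Gamma_q$.

Since $f_p=1$ on $\Sigma_Z$, Lemma 4.1 gives $A_Z(f_pr)=sZ$. The $Y$-coordinate of $sZ$ is $\chi_Y(Z)r_Y$. On each $p$-block $\omega$ is proportional to $f_pr$, so $A_Z\omega=\tau_Z\,\omega$.

Both $\omega$ and $A_Z\omega$ lie in the image of $E_q$. They are therefore proportional on each $q$-block of $K$, and $\omega$ is nowhere zero there. ∎

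**Lemma 7.2.** *If $X\in O_p$ and $Y\in B_0^1\setminus O_p$, then $\tau(X)\ne\tau(Y)$.*

*Proof.* First we show that $|O_p|>1$. If $O_p=\{X\}$, then $X$ is Borel-fixed, and $ps_pX$ has nonzero integer coordinates on $B_0$. By (8), $\|pP_\zeta s_pX\|^2=w(O_p)=1$. This contradicts $k\ge2$.

Suppose now that $\tau(X)=\tau(Y)$, and put
$$y=\frac{X}{f(X)r_X}-\frac{Y}{f(Y)r_Y}.$$
By (1) and the symmetry of $s$, the vector $sy$ vanishes on $B_0^\times$. Write $(1-P_1)s_py=\sum_{Z\in B_0^\times}b_Za_ZZ$. Applying $s_{p'}$ gives
$$(1-P_1)sy=p\sum_{Z\in B_0^\times}b_Z\,r|_{\Sigma_Z}.$$
The sets $\Sigma_Z$ are disjoint, and each meets $B_0^\times$. Indeed, by (7), $Z\in\Sigma_{Z'}$ for some $Z'\in B_0^\times$, and then $Z'\in\Sigma_Z$ by the symmetry of $s_{p'}$. Hence every $b_Z$ is zero.

So $y$ is fixed by $t_p$ and by $s_p^{-1}t_ps_p$, and therefore by $\Gamma_p$. In particular it is $\Delta_p$-fixed. But its support meets $O_p$ only in $X$, which contradicts $|O_p|>1$. ∎

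Put $x=\sum_{X\in O_p}X$. The set $B_0^1$ and the function $f$ are $\Delta$-invariant, so $O_p$ is $\Delta$-stable. Thus $x$ is Borel-fixed for every prime.

**Lemma 7.3.** *Let $\pi$ be a set of primes not containing $p$. If $E_\pi x\ne0$, then the $(\pi\cup\{p\})$-class of $\mathbf 1$ is Steinberg.*

*Proof.* We use induction on $|\pi|$. For $\pi=\varnothing$ the class is $B_0$, which is Steinberg.

Let $\pi=\{q\}$. Since $E_qx\ne0$, the objects $X\in O_p$ are $q$-full. As $h\mid d_X$, the object $Z_1$ is also $q$-full. Let $b$ be its $q$-block. By Lemma 5.1, $b$ contains an object $U$ with $\theta_U^{(q)}\neq1$. Let $B$ be the $p$-block of $U$.

We have $\theta^{(p)}\neq1$ on $b$ and $\theta^{(q)}\neq1$ on $B$. So $f_p=f_q=1$ on $b\cap B$, and
$$\langle f_qr|_b,\,f_pr|_B\rangle=\sum_{Y\in b\cap B}r_Y^2>0 .$$
Thus $E_pE_qV_b\ne0$. Since $b$ lies in the $\{p,q\}$-class of $\mathbf 1$, that class is Steinberg.

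Now let $|\pi|\ge2$. Choose $q\in\pi$ and put $\pi_0=\pi\setminus\{q\}$. By induction, the $\{p,q\}$-class and the $(\pi_0\cup\{p\})$-class of $\mathbf 1$ are Steinberg.

Suppose that the conclusion fails, and put $\omega=E_\pi x$. Then $E_p\omega=0$, so $\langle\omega,f_pr|_{B_0}\rangle=0$. On $O_p$ the vector $f_pr$ has a constant nonzero value $c$. The contribution of $O_p$ to this inner product is therefore
$$c\langle\omega,x\rangle=c\|\omega\|^2\ne0 .$$
Hence $\omega_Y\ne0$ for some $Y\in B_0\setminus O_p$. Since $\omega$ is $t_p$-fixed, $Y\in B_0^1$.

Expand $\omega_Y=(E_{\pi_0}E_qx)_Y$. We find $X\in O_p$ and an object $U$ lying both in the $q$-block of $X$ and in the $\pi_0$-class of $Y$. Lemma 7.1 gives $\tau(U)=\tau(X)$.

A chain of blocks for primes in $\pi_0$ joins $U$ to $Y$. This chain lies in the Steinberg $(\pi_0\cup\{p\})$-class of $\mathbf 1$. Applying Lemma 7.1 along it gives $\tau(U)=\tau(Y)$. This contradicts Lemma 7.2. ∎

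**Proposition 7.4.** *There is a set $R_p\subseteq I$ containing $\mathbf 1$ such that $R_p$ is a union of $q$-blocks for every $q\ne p$, and $r|_{R_p}$ is $\Gamma_p$-invariant.*

*Proof.* Since $x$ is Borel-fixed for each $q$, it has only trivial and Steinberg components for $\Gamma_q$. Hence
$$s_{p'}x=\prod_{q\ne p}\big(1+(s_q-1)\Pi_q\big)x=\sum_{\pi\not\ni p}\Big(\prod_{q\in\pi}(s_q-1)\Big)\Pi_\pi x .$$
Suppose that $\Pi_\pi x\ne0$. This vector is a tensor product of Borel-fixed Steinberg vectors with a vector in the multiplicity space. Since $\langle\beta,(\mathfrak s-1)\beta\rangle\ne0$ in each factor, we have $E_\pi x\neq0$. By Lemma 7.3, the term indexed by $\pi$ is then supported in a Steinberg $(\pi\cup\{p\})$-class.

So $s_{p'}x$ is supported on $p$-full objects. As $a_X$ is constant on $O_p$, Lemma 4.1 applies to $J=O_p$. It gives $s_{p'}(v|_{O_p})=r|_{\Sigma_{O_p}}$. Define
$$R_p=\{Y\in I:\theta^{(p)}_Y=1\}\setminus\Sigma_{O_p}.$$
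This is a union of $q$-blocks for each $q\ne p$. It contains $\mathbf 1$, because $f=1$ on $O_p$ gives $(s_{p'}x)_{\mathbf 1}=\sum_{X\in O_p}u_X=0$.

We have $\theta^{(p)}=1$ on $\Sigma_{O_p}$, so $r|_{R_p}=s_{p'}v'$ with $v'=v|_{B_0^1\setminus O_p}$. By (8), $P_1v=\mathbf 1-(1+1/p)\beta_{\mathbf 1}\beta$. Since $w(O_p)=1$ and $\mathbf 1\notin O_p$,
$$\langle v',\beta\rangle=\beta_{\mathbf 1}\Big(1-\frac{p+1}{p}\cdot\frac{p}{p+1}\Big)=0 .$$
The vector $v'\in V_{B_0}$ is Borel-fixed and orthogonal to $\beta$. By Lemma 5.1 it is $\Gamma_p$-invariant, and hence so is $s_{p'}v'$. ∎

**Proof of Theorem D.** Put $R=\bigcap_pR_p$ and $\delta=r|_R$. For each $p$,
$$\delta=\Big(\prod_{q\ne p}1_{R_q}\Big)(r|_{R_p}).$$
Each $R_q$ with $q\ne p$ is a union of $p$-blocks, so $1_{R_q}$ commutes with $\Gamma_p$. Thus $\delta$ is fixed by every $\Gamma_p$, and $s\delta=\delta$. By (1),
$$\sum_{X\in R}d_X\chi_Y(X)=\varepsilon n\qquad(Y\in R).$$
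Taking $Y=\mathbf 1$ gives $\varepsilon=1$ and $\sum_{X\in R}d_X^2=n>1$. So $R\ne\{\mathbf 1\}$. Since $|\chi_Y(X)|\le d_X$, we also get $\chi_Y(X)=d_X$ for all $X,Y\in R$. This contradicts (H). ∎

## 8. Proofs of Theorems A, B and C

Weakly group-theoretical categories are closed under extensions, equivariantizations, Deligne products, subcategories and Morita equivalence. The same holds for solvable categories, provided the groups involved are solvable [ENO1, Propositions 4.1 and 4.5].

**Lemma 8.1.** *Let $\mathcal D$ be an integral braided fusion category with Müger center $\operatorname{sVec}$. If $8\nmid\dim\mathcal D$, then $\mathcal D$ has a nontrivial faithful grading.*

*Proof.* Let $\psi$ be the fermion and $J$ the set of simple objects of $\mathcal D$. Tensoring with $\psi$ changes the sign of the twist, so it acts freely on $J$. Hence every $\psi$-invariant element of $K_0(\mathcal D)$ has even dimension.

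By [JR], $\mathcal D$ is the centralizer of $\psi$ in a non-degenerate braided category $\mathcal C$ of dimension $2\dim\mathcal D$. Use the notation of §2.1 for $\mathcal C$. We have $S_{X,\psi Y}=\chi_X(\psi)S_{XY}$, where $\chi_X(\psi)$ is $1$ for $X\in J$ and $-1$ otherwise. Orthogonality gives
$$\sum_{X\in J}|S_{XY}|^2=\mu_Y\dim\mathcal D,\qquad \mu_Y=\begin{cases}2&\text{if }\psi Y=Y,\\1&\text{otherwise.}\end{cases}\tag{13}$$
For $Y\in J$ we have $\mu_Y=1$, and the terms for $X$ and $\psi X$ agree. So $2d_Y^2\mid\dim\mathcal D$, and $d_Y$ is odd.

The product $P=\prod_{X\in J}X$ therefore has odd dimension, so $(1-\psi)P\ne0$. Choose $Y\in I$ with $\chi_Y((1-\psi)P)\ne0$. Then $Y\notin J$, and $S_{XY}\ne0$ for all $X\in J$.

The numbers $|\chi_X(Y)|^2/\mu_Y$, for $X\in J$, are algebraic integers. Indeed, if $\mu_Y=2$, then $Y\otimes Y^*\in\mathcal D$ is $\psi$-invariant, so $d_Y^2$ is even. The claim then follows from $d_X^2|\chi_X(Y)|^2=d_Y^2|\chi_Y(X)|^2$, since $d_X$ is odd.

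Taken with multiplicities $d_X^2$, these numbers form a Galois-stable multiset, whose mean is $1$ by (13). By (AG) they all equal $1$. Taking $X=\mathbf 1$ gives $d_Y^2=\mu_Y$, and so $\chi_Y(X\otimes X^*)=d_X^2$ for all $X\in J$.

Thus $Y$ centralizes the adjoint subcategory $\mathcal D_{\mathrm{ad}}$ but not $\psi$. Hence $\mathcal D_{\mathrm{ad}}\ne\mathcal D$, and the universal grading is nontrivial. ∎

**Proof of Theorem A.** Let $\mathcal B$ be a counterexample of least dimension. Its proper fusion subcategories have cube-free dimension, so they are weakly group-theoretical. Hence $\mathcal B$ has no nontrivial faithful grading. It is therefore integral [GN, Theorem 3.10].

Suppose that $\mathcal B$ contains a Tannakian subcategory $\operatorname{Rep}G$ with $G\neq1$. Then $\mathcal B$ is an equivariantization of an extension of a braided category whose dimension divides $\dim\mathcal B/|G|$ [DGNO, §4]. This is impossible by minimality. So every symmetric subcategory of $\mathcal B$ is $\operatorname{Vec}$ or $\operatorname{sVec}$ [DGNO, Corollary 2.50]. By Lemma 8.1, $\mathcal B$ is modular.

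As its universal grading is trivial, $\mathcal B$ has no nontrivial invertible objects [GN, §6]. In particular it does not contain $\operatorname{sVec}$. Every fusion subcategory is therefore non-degenerate, and hence is a Deligne factor [Mü]. By minimality, $\mathcal B$ has no proper nontrivial fusion subcategory. Theorem D makes it pointed, a contradiction. ∎

**Proof of Theorem B.** Let $\operatorname{Rep}G$ be a maximal Tannakian subcategory of $\mathcal C$. Then $\mathcal C$ is a $G$-gauging of its core $\mathcal K$, which is non-degenerate, and $\dim\mathcal C=|G|^2\dim\mathcal K$ [DGNO, Proposition 4.56]. So $|G|$ is square-free and prime to $\dim\mathcal K$.

Natale [Na2, Theorem 1.1] proved that the core of a weakly group-theoretical braided category is pointed, or is the product of an Ising category and a pointed one. By Theorem A this applies to $\mathcal K$. Groups of square-free order are solvable, so $\mathcal C$ is solvable.

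Suppose that $\mathcal K=\mathcal I\boxtimes\mathcal C(A,Q)$. Then $|G|$ and $|A|$ are odd. The factor $\mathcal I$ is $G$-stable, since it is the centralizer of the invertible objects of odd order. The action of $G$ on $\mathcal I$ is trivial, because $\mathcal I$ has no nontrivial tensor autoequivalence and $H^2(G,\mathbb Z/2)=0$. Thus $\mathcal C$ contains $\mathcal I^G\simeq\mathcal I\boxtimes\operatorname{Rep}G$. It follows that $\mathcal C\simeq\mathcal I\boxtimes\mathcal G$, where $\mathcal G$ has odd dimension and hence a pointed core.

For the converse we use the extension theory of [ENO2, CGPW]. The group of braided autoequivalences of $\mathcal C(A,Q)$ is $O(A,Q)$. The obstructions to gauging lie in $H^3(G,A)$ and $H^4(G,\mathbb C^\times)$. The choices are torsors over $H^2(G,A)$ and $H^3(G,\mathbb C^\times)$. The groups with coefficients in $A$ vanish by coprimality. The group $H^4(G,\mathbb C^\times)$ vanishes because all Sylow subgroups of $G$ are cyclic. ∎

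**Proof of Theorem C.** Let $\mathcal A$ have square-free dimension. Its center $\mathcal C=\mathcal Z(\mathcal A)$ has cube-free dimension, so it is solvable by Theorem B. The center is Morita equivalent to $\mathcal A\boxtimes\mathcal A^{\mathrm{op}}$, so $\mathcal A$ is solvable.

Suppose that $\mathcal A$ is integral. Then so are $\mathcal C$ and its de-equivariantization $\mathcal C_G$ by a maximal Tannakian subcategory $\operatorname{Rep}G$. The core is a pointed category $\mathcal C(A,Q)$ of trivial Witt class, so $A$ has a Lagrangian subgroup [DMNO, §5]. By maximality, $A$ has no nonzero $G$-stable isotropic subgroup.

Suppose that some primary part $A_p$ is nonzero. It has order $p^2$ and contains at least two isotropic subgroups of order $p$. So it is a hyperbolic plane, and some $g\in G$ interchanges its two isotropic lines. Such a $g$ acts by $(y,z)\mapsto(cz,c^{-1}y)$, and hence $|A_p^g|=p$.

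The $g$-component of $\mathcal C_G$ has dimension $|A|$ and has $|A^g|$ simple objects [Bi]. Tensoring with $A$ permutes these objects transitively. Each therefore has squared dimension $|A|/|A^g|$, which is divisible by $p$ exactly once. This contradicts integrality.

Thus $A=0$ and $\operatorname{Rep}G$ is Lagrangian. Consequently $\mathcal Z(\mathcal A)\simeq\mathcal Z(\operatorname{Vec}_G^\omega)$ for some $\omega$ [DGNO, §4]. By [ENO1, Theorem 3.1], $\mathcal A$ is Morita equivalent to $\operatorname{Vec}_G^\omega$. ∎
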